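\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage{hyperref}

\newcommand\Z{{\mathbb Z}}
\newcommand\R{{\mathbb R}}
\newcommand\T{{\mathbb T}}
\newcommand\cF{{\mathcal F}}
\newcommand\cG{{\mathcal G}}
\newcommand\cN{{\mathcal N}}
\newcommand\cD{{\mathcal D}}
\newcommand\eps{\varepsilon}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\begin{document}

\title[Semiperiodic Energy Cascades]{Energy Cascades for the Semiperiodic Schr\"odinger Equation Below the Mass-Critical Power}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the defocusing Schr\"odinger equation with nonlinearity $|u|^{\alpha}u$ on $\R^n\times\T$. For every power $0<\alpha<4/n$ other than the cubic one, and for $1<s\le 2$, we prove that a generic initial datum in $H^s$ has an orbit which is unbounded in $H^s$. Thus the threshold $\alpha=4/n$ of the small-data scattering theory on $\R^n\times\T^d$ is sharp in these spaces, and weak turbulence occurs with a single periodic direction, even for short-range powers. The proof produces arbitrarily small solutions in which almost all of the energy is moved up in frequency by an arbitrarily large factor.
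\end{abstract}

\maketitle

\section{Introduction}

A basic question about the defocusing nonlinear Schr\"odinger equation
\begin{equation}\label{eq:NLS}
i\partial_t u+\Delta u=|u|^{\alpha}u,\qquad (x,y)\in\R^n\times\T^d,
\end{equation}
is whether its long-time behavior is decided by the Euclidean factor or by the torus. On $\R^n$ one expects scattering. On $\T^d$ one expects energy to migrate to high frequencies, so that Sobolev norms grow. The latter problem was posed by Bourgain \cite{Bo}; see Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT} and the recent preprint of Chen \cite{Ch} for the cubic equation on $\T^2$.

Hani and Pausader \cite{HP} proposed, on scaling grounds, that the dividing line on the product is $\alpha=4/n$, the mass-critical power of $\R^n$. One side of this picture is well understood. Tzvetkov and Visciglia \cite{TV} proved scattering in $H^1(\R^n\times\T)$ for $\frac4n<\alpha<\frac4{n-1}$. Barron \cite{Ba} established global-in-time Strichartz estimates on $\R^n\times\T^d$ and used them to obtain small-data scattering in $H^{1/2}$ when $\alpha=4/n$, on $\R\times\T$ and on $\R^2\times\T$. See \cite{BCP}, \cite{LG} for endpoint versions of these estimates, and \cite{CGYZ}, \cite{CGZ}, \cite{YZ} for large data.

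Much less is known when $\alpha<4/n$. Hani, Pausader, Tzvetkov and Visciglia \cite{HPTV} constructed solutions with unbounded Sobolev norms for the cubic equation on $\R\times\T^d$, $2\le d\le4$. Their argument uses two special features. The nonlinearity is long-range, so that it continues to act on a dispersing wave, and the lattice $\Z^2$ contains the configurations of rectangles found in \cite{CKSTT}. For $d=1$ they showed instead that small localized solutions stay bounded. Moreover, the powers $\frac2n<\alpha<\frac4n$ are short-range, and on $\R^n$ localized solutions then scatter \cite{TY}. It is therefore not clear that anything changes at $\alpha=4/n$, particularly if $d=1$.

In this paper we show that the behavior does change, already for $d=1$. Recall that \eqref{eq:NLS} is globally well-posed in $H^1(\R^n\times\T)$ for $0<\alpha<\frac{4}{n-1}$ \cite{TV}. Our main result is the following.

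\begin{thm}\label{mainThm}
Let $n\ge1$, $0<\alpha<4/n$ with $\alpha\neq2$, and $1<s\le2$. For every $u_0\in H^s(\R^n\times\T)$ the solution of \eqref{eq:NLS} is bounded in $H^s$ on bounded time intervals. For all $u_0$ in a dense $G_\delta$ subset of $H^s(\R^n\times\T)$,
\[
\limsup_{t\to+\infty}\|u(t)\|_{H^s(\R^n\times\T)}=\infty .
\]
In particular, there are arbitrarily small data whose solutions do not scatter in $H^s$.
\end{thm}

\noindent The condition $\alpha\ne2$ is a restriction only when $n=1$. We assume $s\le2$ so that the norm is finite at all times for every $\alpha$. The limited smoothness of $|u|^\alpha u$ at the origin is not the cause of the growth, which is generated in a region where the solution is close to a non-vanishing wave.

The theorem identifies the threshold exactly, and it applies to tori of any shape.

\begin{cor}\label{cor:threshold}
Let $1<s\le2$, $0<\alpha<\frac4{n-1}$ and $(n,\alpha)\neq(1,2)$. All sufficiently small data in $H^s(\R^n\times\T)$ have orbits bounded in $H^s$ if and only if $\alpha\ge4/n$. If $\alpha<4/n$, then for every $d\geq 1$ and every flat torus $\T^d$, rational or irrational, \eqref{eq:NLS} has global solutions with arbitrarily small data in $H^s$ which are unbounded in $H^s$.
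\end{cor}

As far as we know, the earlier literature contains no unbounded orbit for \eqref{eq:NLS} on a product with $d=1$, with $n\geq2$, or with a short-range power. We do not obtain a rate of growth, and we do not settle the cubic equation on $\R\times\T$. These points are discussed in Section 6.

\subsection{Overview of the rest of the paper}
Theorem \ref{mainThm} is deduced in Section 5 from a finite-time statement about the conserved energy
\[
E(u)=\int \tfrac12|\nabla u|^2+\tfrac1{\alpha+2}|u|^{\alpha+2}.
\]
In the cascade of \cite{CKSTT} the growth of the norm is due to a small fraction of the energy. Here essentially all of the energy moves. Let $\Pi_K$ be the projection onto the two Fourier modes $e^{\pm iKy}$.

\begin{thm}\label{cascadeThm}
Let $0<\alpha<4/n$ with $\alpha\ne2$, let $N\geq1$ be an integer and let $0<\eps<1$. There are $T>0$ and a non-zero $W_0\in C_c^\infty(\R^n\times\T)$, with frequencies in $y$ of size at most $2^N$, such that the following holds. If $\mu>0$, $D$ is a positive integer, and $D/\mu$ is large enough, then the solution of \eqref{eq:NLS} with $u(0)=\mu^{2/\alpha}W_0(\mu x,Dy)$ satisfies
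\[
\tfrac12\big\|\partial_y\Pi_{3^ND}\,u(\mu^{-2}T)\big\|_{L^2}^2>(1-\eps)E(u).
\]
\end{thm}

These data have mass $\mu^{4/\alpha-n}\|W_0\|_{L^2}^2$. Since $\alpha<4/n$ they tend to zero in every Sobolev space as $\mu\to0$, however large $W_0$ is. Furthermore, as $D\to\infty$ the part of $W_0$ which is independent of $y$ makes a negligible contribution to the $H^s$ norm. The main idea of the proof is to use that part as a control.

After some preliminaries in Section 2, we study in Section 3 a controlled equation on the circle. It contains the interaction
\begin{equation}\label{eq:reaction}
(2j,\,2j,\,-j)\longrightarrow(3j,\,0,\,0),
\end{equation}
which preserves the sum of the frequencies and the sum of their squares. This is one of the six-wave resonances which Gr\'ebert and Thomann \cite{GT} used to produce a periodic exchange of energy for the quintic equation on $\T$. We place two of its frequencies at zero, so that the mode $3j$ receives all of the energy. The control selects one value of $j$ at a time and drives \eqref{eq:reaction} almost to completion.

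In Section 4 we remove the control. It is replaced by a long wave, independent of $y$, which passes through the rest of the solution at high speed. Section 6 contains some remarks and open problems.

\subsection{Notation and Basic Assumptions}
We write $A\lesssim B$ if $A\le CB$ with $C$ depending only on $n$ and $\alpha$, and indicate further dependence by subscripts. The circle $\T=\R/2\pi\Z$ carries its normalized measure, and $f_k$ is the $k$-th Fourier coefficient of $f$ in $y$. Except in Section 5.4 we assume that $0<\alpha<4/n$ and $\alpha\neq2$.

Let $F(z)=|z|^\alpha z$ and $\widetilde f=e^{i\theta\partial_y^2}f$. The latter depends on an extra variable $\theta\in\T$, which is included in all norms and integrals of $\widetilde f$. Set
\[
F_\theta(f)=e^{-i\theta\partial_y^2}F(e^{i\theta\partial_y^2}f),\qquad \cF(f)=\int_\T F_\theta(f)\,d\theta .
\]
Thus $\cF(f)_k$ is the coefficient of $e^{i(ky-k^2\theta)}$ in $F(\widetilde f)$.

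The parameters $N,\eps$ are fixed in Sections 3 and 4. A function $f$ of $t\in[0,T]$, of $y$, and possibly of $x$, is called a \emph{cascade} if $f_k(0)=0$ for $|k|>2^N$, if $0<\|\partial_yf(0)\|_{L^2}<\infty$, and if
\begin{equation}\label{eq:cascade}
\|\partial_y\Pi_{3^N}f(T)\|_{L^2}^2>(1-\eps)\|\partial_yf(0)\|_{L^2}^2 .
\end{equation}
Note that \eqref{eq:cascade} is stable under small $L^2$ perturbations of $f(T)$.

\section{Preliminaries}

If $u(t,x,y)=\mu^{2/\alpha}U(\mu^2t,\mu x,Dy)$ and $\Lambda=D^2/\mu^2$, then \eqref{eq:NLS} is equivalent to the equation
\begin{equation}\label{eq:Lambda}
i\partial_tW^\Lambda+\Delta_xW^\Lambda=F_{\Lambda t}(W^\Lambda)
\end{equation}
for $W^\Lambda=e^{-i\Lambda t\partial_y^2}U$. Its formal limit as $\Lambda\to\infty$ is the \emph{resonant system}
\begin{equation}\label{eq:RS}
i\partial_tW+\Delta_xW=\cF(W),
\end{equation}
with Hamiltonian $H(W)=\frac12\|\nabla_xW\|_{L^2}^2+\frac1{\alpha+2}\int|\widetilde W|^{\alpha+2}$.

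As in \cite{TV}, we only use dispersion in $x$. Let $r=\alpha+2$ and $q=\frac{4r}{n\alpha}$. This pair is admissible on $\R^n$, and $q>r$. On a time interval $[0,T]$ define
\[
\|u\|_S=\|u\|_{L^\infty_tL^2_{x,y}}+\|u\|_{L^q_tL^r_xL^2_y},\qquad \|u\|_Z=\|u\|_{L^q_tL^r_xH^1_y},
\]
and let $\cD g=\int_0^te^{i(t-t')\Delta_x}g(t')\,dt'$. The Euclidean Strichartz estimates for functions with values in $L^2_y$ give
\begin{equation}\label{eq:Str}
\|e^{it\Delta_x}f\|_S\lesssim\|f\|_{L^2},\qquad \|\cD g\|_S\lesssim\min\big(\|g\|_{L^{q'}_tL^{r'}_xL^2_y},\|g\|_{L^1_tL^2_{x,y}}\big).
\end{equation}
Let $P_R$ be the product of a smooth Fourier cut-off to $|\xi|\lesssim R$ in $x$ and the projection onto $|k|\le R$ in $y$.

\begin{lemma}\label{lem:local}
Let $\cN$ be one of $F_{\Lambda t}$, $\cF$, $P_R\cF(P_R\,\cdot)$, and consider the equation $i\partial_tu+\Delta_xu=\cN(u)$. The following hold uniformly in $\Lambda$ and $R$.
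\begin{enumerate}
\item[(i)] If $\|u(0)\|_{L^2_xH^1_y}\le A$, there is a unique solution in $C_tL^2_xH^1_y\cap Z$ on an interval depending only on $A$, and $\|u\|_Z\lesssim A$. Hence a solution bounded by $A$ in $L^\infty([0,T];L^2_xH^1_y)$ has $\|u\|_Z\lesssim_{A,T}1$.
\item[(ii)] If $u$ is a solution, $v=e^{it\Delta_x}v_0-i\cD\cN(v)+\mathsf e$, and $\|u\|_Z,\|v\|_Z\le A$, then
\[
\|u-v\|_S\lesssim_{A,T}\|u(0)-v_0\|_{L^2}+\|\mathsf e\|_S .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The embedding $H^1(\T)\subset L^\infty(\T)$ and H\"older's inequality give, on an interval $I$,
\begin{align*}
\|\cN(u)\|_{L^{q'}_tL^{r'}_xH^1_y}&\lesssim|I|^{1-\frac{n\alpha}4}\|u\|_Z^{\alpha+1},\\
\|\cN(u)-\cN(v)\|_{L^{q'}_tL^{r'}_xL^2_y}&\lesssim|I|^{1-\frac{n\alpha}4}(\|u\|_Z+\|v\|_Z)^\alpha\|u-v\|_S .
\end{align*}
Part (i) follows by contraction on a ball of $Z$ with the metric of $S$. For (ii), divide $[0,T]$ into intervals on which $|I|^{1-n\alpha/4}A^\alpha$ is small and apply \eqref{eq:Str} successively.
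\end{proof}

Applying (ii) to translates in $x$ gives
\begin{equation}\label{eq:gradx}
\|\nabla_xu\|_S\lesssim_{A,T}\|\nabla_xu(0)\|_{L^2}.
\end{equation}
For $H^1$ data the solutions of \eqref{eq:Lambda} given by the lemma therefore lie in $C_tH^1$. They correspond to the unique global solutions of \cite{TV}, which conserve mass and energy.

The next lemma is an averaging result of a familiar type; compare \cite{BCM}.

\begin{lemma}\label{lem:avg}
Let $W_0\in C_c^\infty(\R^n\times\T)$. The solution $W$ of \eqref{eq:RS} with datum $W_0$ is global, is bounded in $H^1$, and satisfies $H(W(t))\le H(W_0)$. The solutions $W^\Lambda$ of \eqref{eq:Lambda} with the same datum converge to $W$ in $C([0,T];L^2)$ as $\Lambda\to\infty$, for every $T$.
\end{lemma}

\begin{proof}
The equation with nonlinearity $P_R\cF(P_R\,\cdot)$ has a smooth global solution $W_R$. It conserves mass and the truncated Hamiltonian. It also conserves $\|\partial_yW_R\|_{L^2}$, because this Hamiltonian is invariant under $e^{i\theta\partial_y^2}$. By Lemma \ref{lem:local}, $W_R\to W$ in $S$ on compact intervals of existence of $W$. The bounds on $W$ follow by lower semicontinuity, and they imply that $W$ is global.

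Conservation of energy gives $\|\partial_yW^\Lambda(t)\|_{L^2}^2\le\|\partial_yW_0\|_{L^2}^2+O(\Lambda^{-1})$, so $W^\Lambda$ is bounded in $Z$. By Lemma \ref{lem:local}(ii) it remains to show that $\|\cD[g(t,\Lambda t)]\|_S\to0$, where $g(t,\theta)=F_\theta(W(t))-\cF(W(t))$. This function belongs to $L^{q'}_tC_\theta L^{r'}_xL^2_y$ and has mean zero in $\theta$. By \eqref{eq:Str} and density we may replace it by $e^{im\theta}h(t)f(x,y)$ with $m\ne0$, $h$ smooth and $f$ Schwartz. An integration by parts in time then gives $O(\Lambda^{-1})$.
\end{proof}

Several other limits will be justified by two elementary facts.

\begin{lemma}\label{lem:soft}
Let $X$ be an $L^2$-based Sobolev space, and let $\omega_\nu$ be real Fourier multipliers.
\begin{enumerate}
\item[(i)] Let $u\in C([0,T];X)$. Let $\cN_\nu(t,\cdot)$ be continuous in $t$, and uniformly bounded and Lipschitz on a ball of fixed radius about $u(t)$. If
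\[
\sup_{t\le T}\Big\|u(t)-e^{-it\omega_\nu}f_\nu+i\int_0^te^{-i(t-t')\omega_\nu}\cN_\nu(t',u(t'))\,dt'\Big\|_X\to0,
\]
then for large $\nu$ the solution of $i\partial_tu_\nu=\omega_\nu u_\nu+\cN_\nu(t,u_\nu)$ with datum $f_\nu$ exists on $[0,T]$, and $u_\nu\to u$ in $C([0,T];X)$.
\item[(ii)] Let $g\in L^1([0,T];X)$. If $|\omega_\nu|\to\infty$ almost everywhere on a set outside of which $\widehat g$ vanishes, then $\sup_{t\le T}\|\int_0^te^{it'\omega_\nu}g(t')\,dt'\|_X\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is Gronwall's inequality and a continuity argument. In (ii) we may assume that $g$ is a step function, and then use dominated convergence on the Fourier side.
\end{proof}

In particular (i) applies if the datum and the nonlinearity are fixed, the symbols $\omega_\nu$ converge pointwise, and $u$ solves the limiting equation.

\section{The Controlled Cascade}

Let $p=1+\alpha/2$. For $|z|<b$ define
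\begin{equation}\label{eq:G}
G(b,z)=\int_\T F(be^{i\vartheta}+z)\,d\vartheta .
\end{equation}
We have $F(z)=p^{-1}\partial_{\bar z}|z|^{2p}$. Expanding $|be^{i\vartheta}+z|^{2p}$ as a product of two binomial series gives
\[
G(b,z)=\partial_\rho\Phi(b,|z|^2)\,z,\qquad \Phi(b,\rho)=\frac1p\sum_{l\ge0}\binom pl^2b^{2p-2l}\rho^l .
\]
Let $\cG(b,\cdot)$ be obtained from $G(b,\cdot)$ in the same way as $\cF$ is obtained from $F$. We consider the equation
\begin{equation}\label{eq:control}
i\partial_ta=\kappa^2\partial_y^4a+\cG(b(t),a),\qquad y\in\T,
\end{equation}
where $\kappa>0$ is a constant and the smooth function $b(t)\geq 10$ is the control.

The functional $\int\Phi(b,|\widetilde a|^2)$ is invariant under phase rotations and under $e^{i\theta\partial_y^2}$. Hence \eqref{eq:control} conserves $\|a\|_{L^2}$ and $\|\partial_ya\|_{L^2}$. If both are at most $1$ then
\begin{equation}\label{eq:sup}
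\|\widetilde a(t)\|_{L^\infty}\le\sum_k|a_k(t)|\le3 .
\end{equation}
In this range $G$ is smooth. Smooth data of this size therefore have global smooth solutions, which depend smoothly on the data.

\begin{prop}\label{prop:control}
There are $\kappa,T>0$, a smooth control $b:[0,T]\to[10,\infty)$, and a solution $a$ of \eqref{eq:control} with $\|a\|_{L^2},\|\partial_ya\|_{L^2}\le1$ which is a cascade.
\end{prop}

\subsection{Main Lemmas}
We work near the constant function $1$. Two coefficients will matter:
\[
m(b)=\partial_\rho^2\Phi(b,1),\qquad \gamma(b)=\tfrac16\big(3\partial_\rho^3\Phi+\partial_\rho^4\Phi\big)(b,1).
\]
The hypothesis $\alpha\ne2$ is used twice. First, $\binom p3\ne0$, and so $\gamma(b)>0$. Second, $m(b)$ is $b^{\alpha-2}$ times a power series in $b^{-2}$ with positive constant term. We can therefore fix $b_0\ge10$ such that
\begin{equation}\label{eq:m}
m'\neq0\text{ on }[b_0,\infty),\qquad m\big((b_0,\infty)\big)=(0,m(b_0))\ \text{ or }\ (m(b_0),\infty).
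\end{equation}

Let $\Gamma$ be the set of quadruples of non-zero integers with
\[
k_1+k_2+k_3=k_4,\qquad k_1^2+k_2^2+k_3^2=k_4^2 .
\]
For $c\in H^1(\T)$ of mean zero, put
\begin{equation}\label{eq:C}
\mathcal C(c)_k=\sum_{(k_1,k_2,k_3,k)\in\Gamma}c_{k_1}c_{k_2}c_{k_3}+3\sum_{(k_1,k_2,k,k_4)\in\Gamma}\bar c_{k_1}\bar c_{k_2}c_{k_4}.
\end{equation}
By Young's inequality this map is Lipschitz on bounded subsets of $H^1$.

Fix a trigonometric polynomial $c(0)$ of mean zero, and let $\eta>0$ be small. By the conservation laws, the solution of \eqref{eq:control} with datum $(1-\eta^2\|c(0)\|_{L^2}^2)^{1/2}+\eta c(0)$ has the form
\[
a(t)=e^{i\varphi(t)}\big(\varrho(t)+\eta c(t)\big),\qquad \varrho=(1-\eta^2\|c\|_{L^2}^2)^{1/2},
\]
where $c(t)$ has mean zero and $\|\partial_yc(t)\|_{L^2}$ is constant.

\begin{lemma}\label{lem:expand}
There are smooth real functions $\sigma_0,\sigma_1$ of $b$ such that, for $k\neq0$,
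\begin{equation}\label{eq:c}
i\dot c_k=\big(\kappa^2k^4+m(b)\big)c_k+\eta^2\Big[\big(\sigma_0\|c\|_{L^2}^2-\sigma_1|c_k|^2\big)c_k+\gamma(b)\,\mathcal C(c)_k\Big]+O(\eta^3).
\end{equation}
The remainder is measured in $H^1$. It is uniform in time as long as $b$ stays in a fixed compact subset of $[10,\infty)$.
\end{lemma}

\begin{proof}
Expand $G(b,\varrho+z)=\sum G_{ll'}(b,\varrho)z^l\bar z^{l'}$ to third order and substitute $z=\eta\widetilde c$. The error is $O(\eta^4)$ in the algebra $H^1(\T)$. The coefficients are real. With primes denoting derivatives in $\rho$ at $\rho=\varrho^2$,
\[
G_{00}=\varrho\Phi',\qquad G_{10}=\Phi'+\varrho^2\Phi'',\qquad G_{12}=3G_{30}=\tfrac12(3\varrho^2\Phi'''+\varrho^4\Phi'''').
\]
We must find the coefficient of $e^{i(ky-k^2\theta)}$.

Let $k\ne0$. Pure powers of $\bar z$ do not contribute, since their frequencies in $\theta$ have the wrong sign. Neither do $z^2$ and $z\bar z$, since $(k_1+k_2)^2=k_1^2+k_2^2$ forces $k_1k_2=0$. The monomial $z^2\bar z$ has only the trivial resonances, and contributes $\eta^3G_{21}(2\|c\|_{L^2}^2-|c_k|^2)c_k$. The monomials $z^3$ and $z\bar z^2$ contribute $\eta^3G_{30}\,\mathcal C(c)_k$.

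For $k=0$ the coefficient is $G_{00}+\eta^2G_{11}\|c\|_{L^2}^2+O(\eta^3)$, and so
\[
-\dot\varphi=\Phi'+\eta^2G_{11}\|c\|_{L^2}^2+O(\eta^3).
\]
Insert these expressions in $i\dot c_k=(\kappa^2k^4+\dot\varphi)c_k+\eta^{-1}\cG(b,\varrho+\eta c)_k$. Expanding in $\varrho^2=1-\eta^2\|c\|_{L^2}^2$ gives \eqref{eq:c}.
\end{proof}

The fourth-order dispersion separates the interactions \eqref{eq:reaction} from one another and from the rest of $\Gamma$.

\begin{lemma}\label{lem:arith}
Let $j$ be a positive integer with no prime factors other than $2$ and $3$. A quadruple in $\Gamma$ satisfies
\begin{equation}\label{eq:48}
k_4^4-k_1^4-k_2^4-k_3^4=48j^4
\end{equation}
if and only if it is $\pm(2j,2j,-j,3j)$, up to the order of its first three entries.
\end{lemma}

\begin{proof}
On $\Gamma$ we have $k_1k_2+k_2k_3+k_3k_1=0$. Newton's identities then show that the left side of \eqref{eq:48} equals $-4k_1k_2k_3k_4$. Write $k_1=gA$ and $k_2=gB$ with $A,B$ coprime. Then $k_3(A+B)=-gAB$, so $A+B$ is non-zero and divides $g$. Hence
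\[
(k_1,k_2,k_3,k_4)=h\big(A(A+B),\,B(A+B),\,-AB,\,A^2+AB+B^2\big)
\]
for an integer $h$.

The number $A^2+AB+B^2$ is odd. It is not divisible by $9$, because four times this number is $(2A+B)^2+3B^2$. If \eqref{eq:48} holds it divides $12j^4$, and so equals $1$ or $3$. The value $1$ forces $AB(A+B)=0$. The value $3$ gives $h(2,2,-1,3)$ and its permutations, for which \eqref{eq:48} says that $h=\pm j$.
\end{proof}

For such $j$, let $\mathcal C^j$ be the part of \eqref{eq:C} coming from these quadruples. With real constants $\sigma_0,\sigma_1$ and $\gamma>0$, consider
\begin{equation}\label{eq:d}
i\partial_\tau d_k=\big(\delta(\tau)+\sigma_0\|d\|_{L^2}^2-\sigma_1|d_k|^2\big)d_k+\gamma\,\mathcal C^j(d)_k .
\end{equation}

\begin{lemma}\label{lem:step}
Let $d(0)$ be an even trigonometric polynomial of mean zero with $d_{3j}(0)=0$, and let
\[
0<M<\min\big(|d_j(0)|^2,\tfrac12|d_{2j}(0)|^2\big).
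\]
There are $\tau_*>0$ and a smooth real function $\delta$ on $[0,\tau_*]$, independent of the phases of the $d_k(0)$, with the following property. Between times $0$ and $\tau_*$ the quantities $|d_{\pm j}|^2$, $|d_{\pm2j}|^2$, $|d_{\pm3j}|^2$ change by $-M$, $-2M$, $M$ respectively, and all other $|d_k|$ are constant.
\end{lemma}

\begin{proof}
For even $d$ the function $\mathcal C^j(d)$ is even, and its only non-zero coefficients with $k>0$ are
\[
\mathcal C^j_j=3\bar d_{2j}^{\,2}d_{3j},\qquad \mathcal C^j_{2j}=6\bar d_j\bar d_{2j}d_{3j},\qquad \mathcal C^j_{3j}=3d_jd_{2j}^2 .
\]
Define $h_1,h_2,h_3\geq 0$ by
\[
h_1^2=|d_j(0)|^2-h_3^2,\qquad h_2^2=|d_{2j}(0)|^2-2h_3^2,\qquad h_3'=3\gamma h_1h_2^2,\quad h_3(0)=0 .
\]
The derivative $h_3'$ is bounded below while $h_3^2\le M$, so $h_3^2$ reaches $M$ at a finite time $\tau_*$. Note that $h_1'=-3\gamma h_2^2h_3$ and $h_2'=-6\gamma h_1h_2h_3$. Set
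\[
d_{\pm j}=h_1e^{i\phi_1},\qquad d_{\pm2j}=h_2e^{i\phi_2},\qquad d_{\pm3j}=-ih_3e^{i\phi_3},
\]
where $-\phi_l'=\delta+\sigma_0\|d\|_{L^2}^2-\sigma_1h_l^2$ and $\phi_3(0)=\phi_1(0)+2\phi_2(0)$. The other modes only rotate. This solves \eqref{eq:d} provided that $\phi_3=\phi_1+2\phi_2$ at all times. We ensure this by choosing
\[
\delta=\tfrac12\sigma_1(h_1^2+2h_2^2-h_3^2)-\sigma_0\|d\|_{L^2}^2,
\]
where $\|d\|_{L^2}^2=\|d(0)\|_{L^2}^2-4h_3^2$.
\end{proof}

\subsection{Main Argument}
We now prove Proposition \ref{prop:control}. Fix $\beta>1$ with $\beta^{-N}>1-\eps$. For $0\le l\le N$ and $0\le i\le N-l$, set
\[
M_{l,i}=\beta^{N-l}\binom{N-l}{i}2^i ,
\]
and let $M_{l,i}=0$ for other values of $i$. Take $c(0)$ even, with $c_{\pm2^i}(0)=M_{0,i}^{1/2}$ for $0\le i\le N$ and no other modes. Then
\begin{equation}\label{eq:initial}
\|\partial_yc(0)\|_{L^2}^2=2\beta^N\sum_i\binom Ni8^i=2\beta^N9^N .
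\end{equation}

There is one step for each $j=3^l2^i$ with $l<N$ and $0\le i<N-l$, and the steps are taken in order of increasing $l$. In step $j$ we use Lemma \ref{lem:step} with $M=M_{l+1,i}$. The modes $\pm3j$ are empty before this step. The total amount removed from the mode $3^l2^i$ over all steps is
\[
M_{l+1,i}+2M_{l+1,i-1}=\beta^{-1}M_{l,i}<M_{l,i}.
\]
So the hypotheses of the lemma hold at each step. At the end, each of the modes $\pm3^N$ has squared modulus $M_{N,0}=1$.

It remains to carry out this scheme with \eqref{eq:control}. By \eqref{eq:m} we can choose $\kappa$ so that for each of the finitely many $j$ there is $b_j>b_0$ with
\[
m(b_j)=24\kappa^2j^4 .
\]
Let $\tau_*,\delta$ be given by Lemma \ref{lem:step} for step $j$, with $\sigma_0,\sigma_1,\gamma$ evaluated at $b_j$. Measuring time from the start of the step, we take
\[
b(t)=b_j+\eta^2\,\frac{\delta(\eta^2t)}{m'(b_j)},\qquad 0\le t\le\eta^{-2}\tau_* .
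\]
Between consecutive steps we insert an interval of length one, on which $b$ is interpolated smoothly within a fixed compact subset of $(b_0,\infty)$.

We claim that, along a sequence $\eta\to0$, the moduli $(|c_k|)_k$ at the start and end of each step converge to those of the scheme in the norm $(\sum k^2|\cdot|^2)^{1/2}$. By \eqref{eq:c} they change by $O(\eta^2)$ between steps. Suppose that the claim holds at the start of step $j$. After passing to a subsequence, $c$ itself converges there in $H^1$ to an even trigonometric polynomial $d(0)$ with the prescribed moduli. Let $d(\tau)$ be the corresponding solution of \eqref{eq:d}, and write
\[
c_k(t)=e^{-i(\kappa^2k^4+m(b_j))t}\,d_k^\eta(\tau),\qquad \tau=\eta^2t .
\]
We have $m(b)=m(b_j)+\eta^2\delta+O(\eta^4)$. By \eqref{eq:c}, $d^\eta$ therefore solves \eqref{eq:d} up to an error $O(\eta)$ in $H^1$, except that $\mathcal C^j$ is replaced by the full sum \eqref{eq:C} with each term multiplied by
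\[
\exp\big(\pm i\eta^{-2}\kappa^2(k_4^4-k_1^4-k_2^4-k_3^4-48j^4)\tau\big).
\]
By Lemma \ref{lem:arith} the terms which do not oscillate are exactly those of $\mathcal C^j$. When evaluated on $d(\tau)$ only finitely many of the other terms are non-zero, and their time integrals tend to zero. Lemma \ref{lem:soft}(i) gives $d^\eta\to d$ in $C([0,\tau_*];H^1)$, which proves the claim.

At the final time, $\|\partial_y\Pi_{3^N}c\|_{L^2}^2\to2\cdot9^N$. By \eqref{eq:initial} and the choice of $\beta$, the solution $a$ is a cascade for some small $\eta$. \qed

\section{The Control-Removal Argument}

We now fix $\kappa,T,b,a$ as in Proposition \ref{prop:control}, and prove the following.

\begin{prop}\label{prop:RS}
There is $W_0\in C_c^\infty(\R^n\times\T)$ such that the solution of \eqref{eq:RS} with datum $W_0$ is a cascade on $[0,T]$.
\end{prop}

In the first two steps $x$ is a single real variable. All nonlinearities there are evaluated where they are smooth, so higher regularity persists by the usual tame estimates. We write $\mathcal H=C^\infty([0,T];H^\infty(\R\times\T))$.

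\subsection{The Fourth-Order Dispersion}
The term $\kappa^2\partial_y^4$ arises by giving the $k$-th mode the frequency $-\kappa k^2$ in $x$.

\begin{lemma}\label{lem:twist}
There is a cascade $w\in\mathcal H$ with $\|\widetilde w\|_{L^\infty}\le4$ which solves
\begin{equation}\label{eq:w}
i\partial_tw+\partial_x^2w=\cG(b(t),w).
\end{equation}
\end{lemma}

\begin{proof}
Let $\chi\in C_c^\infty(\R)$ satisfy $0\le\chi\le1$ and $\chi=1$ on $[0,1]$. For each $z\in\R$, let $A(t,z,\cdot)$ solve \eqref{eq:control} with datum $\chi(z)a(0)$. Then $A$ is smooth and compactly supported in $z$, and $|\widetilde A|\le3$ by \eqref{eq:sup}. If $\int\chi^2$ is close enough to $1$, then $A$ is a cascade.

The map $\cG$ commutes with $e^{i\theta\partial_y^2}$ for every $\theta$. Hence $w(t,x)=e^{i\kappa x\partial_y^2}A^L(t,x/L)$ solves \eqref{eq:w} if and only if
\[
i\partial_tA^L+(L^{-1}\partial_z+i\kappa\partial_y^2)^2A^L=\cG(b(t),A^L).
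\]
Take $A^L(0)=A(0)$. The real symbols $(\xi/L-\kappa k^2)^2$ converge pointwise to $\kappa^2k^4$ as $L\to\infty$. By Lemma \ref{lem:soft}(i), $A^L\to A$ in $C([0,T];H^2(\R\times\T))$. The $H^2$ norm controls $\|\widetilde f\|_{L^\infty}$, so any large $L$ will do.
\end{proof}

\subsection{The Fast Background}
Extend $b$ to a smooth function $\R\to[10,\infty)$ which equals $10$ outside a compact set.

\begin{lemma}\label{lem:fast}
There are $\lambda>0$ and a cascade $U^\sharp\in\mathcal H$ such that $B_\infty+U^\sharp$ solves \eqref{eq:RS} on $[0,T]\times\R\times\T$, where $B_\infty$ is the plane wave solution
\[
B_\infty=10\,e^{i(\lambda x-\lambda^2t-10^\alpha t)}.
\]
\end{lemma}

\begin{proof}
Let $g^\lambda(t,z)$ solve
\[
i\partial_tg^\lambda+(2\lambda)^{-2}\partial_z^2g^\lambda=F(g^\lambda),\qquad g^\lambda(0,z)=b(z).
\]
Apply Lemma \ref{lem:soft}(i) in $H^3(\R)$ to $g^\lambda-10e^{-i10^\alpha t}$. For large $\lambda$ the solution exists on $[0,T]$, and $g^\lambda-b(z)e^{-itb(z)^\alpha}\to0$ in $C([0,T];H^3)$. Put
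\[
b^\lambda(t,x)=g^\lambda\big(t,\,t-\tfrac{x}{2\lambda}\big).
\]
By Galilean invariance, $B=e^{i(\lambda x-\lambda^2t)}b^\lambda$ is a solution of \eqref{eq:RS} independent of $y$, and $B-B_\infty\in\mathcal H$. For large $\lambda$ the functions $b^\lambda$ satisfy $|b^\lambda|\ge9$ and are bounded in $C^2_x$. They converge in $C^2_{x,\mathrm{loc}}$, uniformly in $t$, to
\[
b^\infty(t)=b(t)e^{-itb(t)^\alpha}.
\]

We look for a solution of \eqref{eq:RS} of the form
\begin{equation}\label{eq:ansatz}
B(t,x)+w^\lambda(t,x,y,\lambda x-\lambda^2t),
\end{equation}
where $w^\lambda$ is periodic in its last variable $\vartheta$ and $w^\lambda(0)=w(0)$. It is enough to solve
\begin{equation}\label{eq:lift}
i\partial_tw^\lambda=\omega_\lambda w^\lambda+\cN_\lambda(t,w^\lambda),\qquad \cN_\lambda(t,f)=\cF(e^{i\vartheta}b^\lambda+f)-F(e^{i\vartheta}b^\lambda),
\end{equation}
where $\omega_\lambda$ multiplies $e^{i(\xi x+l\vartheta)}$ by
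\[
(\xi+l\lambda)^2-l\lambda^2=\xi^2+2l\lambda\xi+(l^2-l)\lambda^2 .
\]
This symbol equals $\xi^2$ when $l=0$. Its modulus tends to infinity with $\lambda$ whenever $l\ne0$ and $\xi\neq0$.

We work in the algebra $X=H^2(\R\times\T^2)$, and regard the function $w$ of Lemma \ref{lem:twist} as independent of $\vartheta$. On a small ball about $w(t)$ we have $|\widetilde f|\le5$, so the argument of $F$ stays away from zero. The maps $\cN_\lambda$ are therefore uniformly bounded and Lipschitz there. By dominated convergence $\cN_\lambda(t,w(t))$ converges in $L^1([0,T];X)$ to
\[
\cN_\infty(t)=\cF(e^{i\vartheta}b^\infty(t)+w(t))-F(e^{i\vartheta}b^\infty(t)).
\]
By \eqref{eq:G}, the mean of $\cN_\infty$ in $\vartheta$ is $\cG(b(t),w(t))$. By Lemma \ref{lem:soft}(ii), the Duhamel integral of the rest of $\cN_\infty$ tends to zero. Since $w$ solves \eqref{eq:w}, Lemma \ref{lem:soft}(i) applies to \eqref{eq:lift} and gives $w^\lambda\to w$ in $C([0,T];X)$.

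Restriction to $\vartheta=\lambda x-\lambda^2t$ maps $X$ to $L^2(\R\times\T)$ uniformly in $\lambda$, by Sobolev embedding in $\vartheta$. Since $B$ does not depend on $y$, the function \eqref{eq:ansatz} is a cascade for large $\lambda$. We obtain $U^\sharp$ by subtracting $B_\infty$.
\end{proof}

\subsection{Reduction to Finite Mass}
The solution just constructed has infinite mass. Cutting it off creates a large error, in a region where $F$ is not smooth. We will make this error relatively small by using many copies of $U^\sharp$. This requires a stability estimate which is uniform in the volume. We prove one by the relative energy method, as in Struwe \cite{St}.

\begin{lemma}\label{lem:ws}
Let $V\in C_c^\infty([0,T]\times\R^n\times\T)$ satisfy $|\widetilde V|+|\partial_t\widetilde V|\le A$, and put $\mathsf e=i\partial_tV+\Delta_xV-\cF(V)$. If $W$ solves \eqref{eq:RS} with $W(0)=V(0)$, then
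\[
\sup_{t\le T}\|W-V\|_{L^2}\lesssim_{A,T}\sup_{t\le T}\big(\|\mathsf e\|_{L^2}+\|\partial_t\mathsf e\|_{L^2}\big).
\]
\end{lemma}

\begin{proof}
Let $f=W-V$, let $K$ be the supremum on the right side, and let $\langle\cdot,\cdot\rangle$ be the real $L^2$ pairing. By Lemma \ref{lem:avg} we have $f\in L^\infty_tH^1$ and $\partial_tf\in L^\infty_tH^{-1}$, which justifies the computations below. First,
\begin{equation}\label{eq:mass}
\frac12\frac d{dt}\|f\|_{L^2}^2=\int\big(|\widetilde V+\widetilde f|^\alpha-|\widetilde V|^\alpha\big)\operatorname{Im}\big(\widetilde V\,\overline{\widetilde f}\,\big)-\operatorname{Im}\int\mathsf e\bar f .
\end{equation}
The first integrand is $O(|\widetilde V|^\alpha|\widetilde f|^2)$ where $|\widetilde f|\le|\widetilde V|$, and $O(|\widetilde V||\widetilde f|^{\alpha+1})$ elsewhere. If $\alpha\le1$ both bounds are $O(A^\alpha|\widetilde f|^2)$, and Gronwall's inequality completes the proof.

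Suppose that $\alpha>1$, and let $Y=\|f\|_{L^2}^2+\int|\widetilde f|^{\alpha+2}$. Then \eqref{eq:mass} gives
\begin{equation}\label{eq:mass2}
\|f(t)\|_{L^2}^2\lesssim_{A,T}K^2+\int_0^tY .
\end{equation}
The gradient of $H$ at $V$ is $iV_t-\mathsf e$. By the uniform convexity of $|z|^{\alpha+2}$,
\begin{equation}\label{eq:convex}
\int|\widetilde f|^{\alpha+2}\lesssim H(W)-H(V)-\langle iV_t-\mathsf e,f\rangle .
\end{equation}
The energy inequality of Lemma \ref{lem:avg} gives $H(W)-H(V)\le\int_0^t\langle\mathsf e,V_t\rangle$. Differentiating the equation for $V$ and using the symmetry of the derivative $F'$, we also find
\[
\frac d{dt}\langle iV_t,f\rangle=\langle\mathsf e_t,f\rangle+\langle\mathsf e,V_t\rangle-\big\langle\widetilde V_t,\ F(\widetilde V+\widetilde f)-F(\widetilde V)-F'(\widetilde V)\widetilde f\,\big\rangle .
\]
Since $|F''(z)|\lesssim|z|^{\alpha-1}$, the last term is $O_A(Y)$. On substitution in \eqref{eq:convex} the integrals of $\langle\mathsf e,V_t\rangle$ cancel. Together with \eqref{eq:mass2} this yields $Y(t)\lesssim_{A,T}K^2+\int_0^tY$, and we conclude by Gronwall's inequality.
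\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:RS}]
Fix $\lambda$ and $U^\sharp$ as in Lemma \ref{lem:fast}. Let $\ell$ be a large multiple of $2\pi/\lambda$. Let $\psi\in C_c^\infty(-\frac12,\frac12)$ equal $1$ on $[-\frac14,\frac14]$, and put $U_\ell=\psi(x/\ell)U^\sharp$. The function
\[
V_\ell(t,x,y)=B_\infty(t,x)+\sum_{h\in\Z}U_\ell(t,x-h\ell,y)
\]
is $\ell$-periodic in $x$. All derivatives of $\widetilde V_\ell$ are bounded uniformly in $\ell$.

On the period $|x|\le\ell/2$, its error in \eqref{eq:RS} vanishes for $|x|<\ell/4$. On the rest of the period the error equals
\[
(i\partial_t+\partial_x^2)U_\ell-\big(\cF(B_\infty+U_\ell)-\cF(B_\infty)\big).
\]
Here $|\widetilde U_\ell|\le1$ for large $\ell$, and every Sobolev norm of $U_\ell$ and of its time derivatives on $|x|\ge\ell/4$ tends to zero. So the error and its time derivative tend to zero in $L^2$ of one period, uniformly in $t$, as $\ell\to\infty$.

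For a large integer $J$, let $Q=[-\frac\ell2,(J-\frac12)\ell]^n$. Let $\zeta$ be a cut-off on $\R^n$ which equals $1$ on $Q$, is supported within distance $1$ of $Q$, and has uniformly bounded derivatives. Set $V=\zeta(x)V_\ell(t,x_1,y)$ and $\mathfrak m=J^n\ell^{n-1}$, and let $J,\ell\to\infty$. The part of the support outside $Q$ has measure $O((J\ell)^{n-1})=o(\mathfrak m)$. Since $F$ is $C^1$, the error $\mathsf e$ and its time derivative are bounded in $L^2_y$ there. Hence
\[
\sup_{t\le T}\big(\|\mathsf e\|_{L^2}^2+\|\partial_t\mathsf e\|_{L^2}^2\big)=o(\mathfrak m).
\]
Take $W_0=V(0)$. Lemma \ref{lem:ws} gives $\|W(T)-V(T)\|_{L^2}^2=o(\mathfrak m)$. On the other hand,
\begin{align*}
\mathfrak m^{-1}\|\partial_yV(0)\|_{L^2}^2&\to\|\partial_yU^\sharp(0)\|_{L^2}^2,\\
\mathfrak m^{-1}\|\partial_y\Pi_{3^N}V(T)\|_{L^2}^2&\to\|\partial_y\Pi_{3^N}U^\sharp(T)\|_{L^2}^2 .
\end{align*}
The cut-offs create no new frequencies in $y$, so $W$ is a cascade for large $J$ and $\ell$.
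\end{proof}

\subsection{Proof of Theorem \ref{cascadeThm}}
Take $W_0$ from Proposition \ref{prop:RS}, and let $\Lambda=D^2/\mu^2$. By scaling,
\begin{align*}
E(u)&=\tfrac12\mu^{\frac4\alpha-n}D^2\big(\|\partial_yW_0\|_{L^2}^2+O(\Lambda^{-1})\big),\\
\|\partial_y\Pi_{3^ND}\,u(\mu^{-2}T)\|_{L^2}^2&=\mu^{\frac4\alpha-n}D^2\,\|\partial_y\Pi_{3^N}W^\Lambda(T)\|_{L^2}^2 .
\end{align*}
By Lemma \ref{lem:avg}, $W^\Lambda(T)\to W(T)$ in $L^2$ as $\Lambda\to\infty$. The theorem now follows from \eqref{eq:cascade}. \qed

\section{Growth of Sobolev Norms}

In this section we deduce Theorem \ref{mainThm} and Corollary \ref{cor:threshold} from Theorem \ref{cascadeThm}.

\subsection{Growth in Finite Time}
Since the cascade is almost complete, it can also be run backwards. This gives growth at every positive regularity other than the conserved one.

\begin{prop}\label{prop:inflation}
Let $s>0$ with $s\ne1$, and let $\delta>0$. There are a global finite-energy solution of \eqref{eq:NLS} on $\R^n\times\T$ and a time $t>0$ such that
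\[
\|u(0)\|_{H^s}<\delta,\qquad \|u(t)\|_{H^s}>\delta^{-1}.
\]
If $s>1$ one can take $u(0)\in C_c^\infty$.
\end{prop}

\begin{proof}
Apply Theorem \ref{cascadeThm} with $N$ large, and let $\mathcal E=\|\partial_yW_0\|_{L^2}^2$. For a constant $K>0$ to be chosen, define $\mu$ by $\mu^{4/\alpha-n}D^{2s}=K$, and let $D\to\infty$. Then $\mu\to0$, because $\alpha<4/n$. Write $t=\mu^{-2}T$. We have
\[
\|u(0)\|_{H^s}^2\to K\big\||\partial_y|^sW_0\big\|_{L^2}^2 .
\]

If $s>1$, take $\eps=\frac12$. The limit above is at most $4^{N(s-1)}K\mathcal E$, while $\|u(t)\|_{H^s}^2\ge\frac12\,9^{N(s-1)}K\mathcal E$. The ratio of these bounds tends to infinity with $N$, so it remains to choose $N$ and then $K$.

If $s<1$, take $\eps=9^{N(s-1)}$. The limit above is at least $4^{N(s-1)}K\mathcal E$. By conservation of energy, the modes $k\neq\pm3^N$ contribute at most $\eps\mathcal E+o(1)$ to $\|\partial_yW^\Lambda(T)\|_{L^2}^2$. The norms $\|W^\Lambda(T)\|_{L^2}$ and $\|\nabla_xW^\Lambda(T)\|_{L^2}$ stay bounded, the latter by \eqref{eq:gradx}. Therefore
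\[
\|u(t)\|_{H^s}^2\le2\cdot9^{N(s-1)}K\mathcal E+o(1).
\]
We choose $N$ and $K$ as before, and use the solution $\overline{u(t-\cdot)}$.
\end{proof}

\subsection{Persistence of Regularity}
By Lemma \ref{lem:local} with $\Lambda=1$ and the conservation laws, two solutions of \eqref{eq:NLS} whose data have $H^1$ norm at most $A$ satisfy
\begin{equation}\label{eq:Lip}
\sup_{|t|\le T}\|u(t)-v(t)\|_{L^2}\lesssim_{A,T}\|u(0)-v(0)\|_{L^2}.
\end{equation}
We combine this with Kato's method of differentiating in time \cite{Ka}.

\begin{lemma}\label{lem:persist}
If $1<s\le2$ and $\|u_0\|_{H^1}\le A$, then $\sup_{|t|\le T}\|u(t)\|_{H^s}\lesssim_{A,T,s}\|u_0\|_{H^s}$.
\end{lemma}

\begin{proof}
First let $s=2$. Since $\alpha<\frac4{n-1}$, Sobolev embedding and interpolation give $\|F(u_0)\|_{L^2}\lesssim A^\alpha\|u_0\|_{H^2}$. The time-independent function $u_0$ solves \eqref{eq:NLS} with error $\Delta u_0-F(u_0)$. Its $Z$ norm on $[0,h]$ is at most $1$ for small $h$. Lemma \ref{lem:local}(ii) then gives $\|u(h)-u_0\|_{L^2}\lesssim_Ah\|u_0\|_{H^2}$.

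By \eqref{eq:Lip} the same bound holds for $u(t+h)-u(t)$. Hence $g=-\Delta u+F(u)$ satisfies $\|g(t)\|_{L^2}\lesssim_{A,T}\|u_0\|_{H^2}$. Let $\delta_h$ be a spatial difference operator of step $h$. Since $F$ is monotone,
\[
\|\nabla\delta_hu\|_{L^2}^2\le\langle\delta_hg,\delta_hu\rangle\le|h|\,\|g\|_{L^2}\|\nabla\delta_hu\|_{L^2}.
\]
This proves the case $s=2$.

For $s<2$, let $Q_{\le R}$ be the projection onto all spatial frequencies of size at most $R$. We compare $u$ with the solution whose datum is $Q_{\le R}u_0$. By \eqref{eq:Lip} and the case $s=2$,
\[
\|Q_{>R}u(t)\|_{L^2}\lesssim_{A,T}\|Q_{>R}u_0\|_{L^2}+R^{-2}\|Q_{\le R}u_0\|_{H^2}.
\]
Multiply by $R^s$ and sum the squares over dyadic $R\ge1$.
\end{proof}

\subsection{Proof of Theorem \ref{mainThm}}
The first assertion is Lemma \ref{lem:persist}. For the second we use a category argument of the kind introduced in this context by Hani \cite{Ha}. Let
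\[
\mathcal O_M=\Big\{u_0\in H^s:\ \sup_{t\ge0}\|u(t)\|_{H^s}>M\Big\}.
\]
This set is open, by \eqref{eq:Lip} and the lower semicontinuity of the $H^s$ norm under $L^2$ convergence.

To see that it is dense, fix $u_0\in H^s$ and $\delta>0$. Proposition \ref{prop:inflation} provides a solution $v$ and a time $t_*$ with $\|v(0)\|_{H^s}<\delta$ and $\|v(t_*)\|_{H^s}>M$. Let $v^h$ be the translate of $v$ by $h\in\R^n$, and let $u^h$ be the solution with datum $u_0+v^h(0)$. We have
\[
|F(u+v^h)-F(u)-F(v^h)|\lesssim|u|^\alpha|v^h|+|u||v^h|^\alpha .
\]
Since $u,v\in Z$ on $[0,t_*]$, the right side tends to zero in $L^{q'}_tL^{r'}_xL^2_y$ as $|h|\to\infty$. By Lemma \ref{lem:local}(ii), $u^h-u-v^h\to0$ in $S$. Thus $u^h(t_*,\cdot+h,\cdot)$ converges weakly in $L^2$ to $v(t_*)$, and $\|u^h(t_*)\|_{H^s}>M$ for large $|h|$.

By Baire's theorem, the intersection of the sets $\mathcal O_M$ over positive integers $M$ is a dense $G_\delta$. Its orbits are unbounded on $[0,\infty)$ and bounded on compact intervals. \qed

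\subsection{Proof of Corollary \ref{cor:threshold}}
Suppose that $\alpha<4/n$. The claim on $\R^n\times\T$ is contained in Theorem \ref{mainThm}. If $\T^d$ is any flat torus, choose a non-trivial character $e^{i\omega\cdot y}$. Every solution $u$ on $\R^n\times\T$ gives the solution $|\omega|^{2/\alpha}u(|\omega|^2t,|\omega|x,\omega\cdot y)$ on $\R^n\times\T^d$, with comparable $H^s$ norm.

Boundedness for $\frac4n\le\alpha<\frac4{n-1}$ is part of the standard small-data theory (compare \cite{TV}), and we recall the argument. Let $q_0=2+\frac4n$ and $q_1=\frac{\alpha(n+2)}2\ge q_0$. Choose $r_1$ so that $(q_1,r_1)$ is admissible on $\R^n$. On the whole time axis, set
\[
S_*=L^\infty_tL^2_{x,y}\cap L^{q_0}_{t,x}L^2_y\cap L^{q_1}_tL^{r_1}_xL^2_y,\qquad Z_*=L^{q_1}_{t,x}L^\infty_y .
\]
We have $n(\frac1{r_1}-\frac1{q_1})=\frac n2-\frac2\alpha<\frac12$. Bernstein's inequality in $x$ and the bound $\|f\|_{L^\infty_y}^2\lesssim\|f\|_{L^2_y}\|f\|_{H^1_y}$ therefore give $\|u\|_{Z_*}\lesssim\|u\|_{S_*}+\|\nabla u\|_{S_*}$. Also,
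\[
\big\||u|^\alpha g\big\|_{L^{q_0'}_{t,x}L^2_y}\le\|u\|_{Z_*}^\alpha\|g\|_{S_*}.
\]
By the Strichartz estimates, small $H^1$ data have solutions which are small in $Z_*$. For functions small in $Z_*$ the analogue of Lemma \ref{lem:local}(ii) holds uniformly in $T$. The proof of Lemma \ref{lem:persist} then gives $\sup_t\|u(t)\|_{H^s}\lesssim_s\|u_0\|_{H^s}$. \qed

\section{Additional Remarks}

\begin{remark}
When $\alpha=2$ the coefficient $\gamma$ vanishes identically. In fact the resonant system \eqref{eq:RS} then conserves the mass of every mode in $y$, so Proposition \ref{prop:RS} is false. We do not know whether every smooth solution of the defocusing cubic equation on $\R\times\T$ has bounded Sobolev norms.
\end{remark}

\begin{remark}
The data in Theorem \ref{cascadeThm} are spread over a large region, and in Section 5.3 they are also translated far from the origin. They are not small in the weighted norms of the short-range scattering theory. Our results also say nothing about scattering in $H^1$, since the energies of the successive cascades tend to zero. It would be interesting to know whether a fixed amount of energy can pass through infinitely many of the interactions \eqref{eq:reaction}. This would rule out scattering in the energy space.
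\end{remark}

\begin{remark}
The parameters $\eta^{-1}$, $L$, $\lambda$, $(\ell,J)$ and $\Lambda$ are chosen one after another by qualitative arguments, so the proof gives no rate in Theorem \ref{mainThm}. The defocusing sign is used for the a priori bounds and in Lemma \ref{lem:ws}. It is also used in Section 3.2, where the shift $m(b)$ must have the same sign as $\kappa^2$.
\end{remark}

\end{document}
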